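# Quenched uniqueness, thermodynamic limit and scaling limit for disordered gradient interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cotar and Külske proved that uniformly convex gradient models with disorder have a unique Gibbs measure of each tilt among shift-covariant measures with ergodic annealed law. For independent disorder we remove the covariance and ergodicity restrictions. Almost surely, and for all slopes simultaneously, there is exactly one gradient Gibbs measure with that slope. It is the limit of the finite-volume measures for every boundary condition of that slope. The random field needs only mean zero and finite variance. This settles the convergence problem left open in dimension three. For $d\ge3$ we also prove the membrane scaling limit conjectured by Dario, Harel and Peled. For general stationary ergodic disorder we give a necessary and sufficient condition for existence, under which covariant uniqueness holds.

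## 1. Results

### 1.1 Setting

Write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$, and let $\nabla^*$ be the adjoint of $\nabla$. Put $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, $\ell_u(x)=u\cdot x$ and $\langle x\rangle=1+|x|$.

The disorder $\omega=(V_{x,1},\dots,V_{x,d},\xi_x)_{x\in\mathbb Z^d}$ is stationary and ergodic. For a fixed $\lambda\in(0,1)$ we assume
$$V_{x,i}\in C^2(\mathbb R),\qquad V_{x,i}'(0)=0,\qquad \lambda\le V_{x,i}''\le1 .$$
The upper bound $1$ is a normalization, obtained by rescaling heights. The potentials need not be even. The Hamiltonian
$$H(\phi)=\sum_{x,i}V_{x,i}(\nabla_i\phi(x))-\sum_x\xi_x\phi(x)$$
contains model A of [CK15] (deterministic $V$) and model B ($\xi=0$). For a vector field $\eta$, we write $V'(\eta)$ for the field $V'_{x,i}(\eta_i(x))$.

Let $\mathcal X$ be the space of gradient fields with the product topology. For $\rho=\nabla\psi$, let $\mu_L^\rho[\omega]$ be the law of $\nabla\phi$ under the probability measure proportional to $e^{-H}d\phi_{\Lambda_L}$, with $\phi=\psi$ off $\Lambda_L$. A *gradient Gibbs measure* satisfies the DLR equations $\mu=\int\mu_L^\rho[\omega]\,\mu(d\rho)$ for all $L$. A measurable family $\mu[\omega]$ is *covariant* if it commutes with shifts, and *tempered* if $\mathbb E\,\mu[\omega](|\eta(0)|^2)<\infty$.

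The set of configurations of *slope* $u$ is
$$\mathcal X_u=\{\eta\in\mathcal X:\ \eta(\lfloor r\,\cdot\rfloor)\rightharpoonup u\text{ weakly in }L^2_{\rm loc}(\mathbb R^d)\text{ as }r\to\infty\}.$$
Equivalently, the mean of $|\eta|^2$ over $\Lambda_r$ stays bounded, and the mean of $\eta$ over the dilates of any rectangle tends to $u$. By the ergodic theorem, a tempered covariant measure with ergodic annealed law and expected tilt $u$ is almost surely carried by $\mathcal X_u$.

We use two hypotheses.

**(H)** $\xi=\nabla^*f$ for a stationary, square-integrable vector field $f=f(\omega)$.

**(I)** The variables $(V_{x,1},\dots,V_{x,d},\xi_x)$ are i.i.d. in $x$. Either $\xi=0$ and $d\ge1$, or $d\ge3$, $\mathbb E\xi_0=0$ and $\mathbb E\xi_0^2<\infty$.

Hypothesis (I) implies (H). Take $f=\nabla G*\xi$, where $G$ is the Green function of $\nabla^*\nabla$, and use $|\nabla G(x)|\le C\langle x\rangle^{1-d}$.

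### 1.2 Previous results

Without disorder, Funaki and Spohn [FS] proved uniqueness of the tempered ergodic measure of each tilt. With an i.i.d. field, tempered covariant measures do not exist for $d=2$ [EK], and they exist for $d\ge3$ if the field is centred [CK12]. The best results I know on the three questions treated here are as follows.

* **Uniqueness.** Cotar and Külske [CK15] proved existence and uniqueness among tempered covariant measures with given tilt and ergodic annealed law. For model B the disorder is stationary. For model A the field must be i.i.d. and symmetric, and must satisfy a Poincaré inequality if $d=3$. The later works [BC, BCS] concern non-convex potentials and remain within covariant or invariant classes.
* **Thermodynamic limit.** Dario [D] proved that $\mu_L^0[\omega]$ converges, with a rate, for independent symmetric fields, even $V$ and $d\ge4$. He left $d=3$ open.
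* **Scaling limit.** Dario, Harel and Peled [DHP] determined the order of the fluctuations. In their Section 7 they conjectured convergence to the continuum membrane model, as for quadratic $V$.

### 1.3 New results

**Theorem 1 (stationary ergodic disorder).** Let $d\ge1$. A tempered covariant gradient Gibbs measure exists if and only if (H) holds. Under (H), for each $u$ there is such a measure $\mu^u[\omega]$ with expected tilt $u$ and ergodic annealed law. It is almost surely extremal. Every covariant gradient Gibbs measure carried by $\mathcal X_u$ equals it almost surely.

This removes the independence, symmetry and Poincaré assumptions from the main theorem of [CK15]. The next theorem removes covariance.

**Theorem 2 (quenched uniqueness and thermodynamic limit).** Assume (I). For almost every $\omega$, the following holds simultaneously for all $u\in\mathbb R^d$. There is exactly one gradient Gibbs measure $\mu$ for $\omega$ with $\mu(\mathcal X_u)=1$. It is extremal, and
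$$\mu_L^\rho[\omega]\to\mu\quad\text{weakly as }L\to\infty,\qquad\text{for every }\rho\in\mathcal X_u .$$

For fixed $u$, this measure is almost surely $\mu^u[\omega]$. The case $d=3$, $\rho=0$ answers the question left open in [D] for i.i.d. fields.

We show below that $u\mapsto\mathbb E\,\mu^u[\omega](V'(\eta)(0))$ is $C^1$, and that its Jacobian $\bar a(u)$ satisfies $q\cdot\bar a(u)q\ge\lambda|q|^2$.

**Theorem 3 (scaling limit).** Let $d\ge3$, let $V_{x,i}=V$ be deterministic, and let $\xi$ be i.i.d. with mean zero and variance $\sigma^2<\infty$. Fix $u$, and consider either of the following cases.

(a) $\mathcal O=\mathbb R^d$, $\eta\sim\mu^u[\omega]$, $\mathbf g\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, $g=-\operatorname{div}\mathbf g$, and
$$X_L=L^{-d/2-1}\sum_x\mathbf g(x/L)\cdot(\eta(x)-u).$$

(b) $\mathcal O=(-1,1)^d$, $\phi$ is the interface in $\Lambda_L$ with boundary values $\ell_u$, $g\in C_c^\infty(\mathcal O)$, and, with $\mathbb E\phi$ the annealed mean,
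$$X_L=L^{-d/2-2}\sum_x g(x/L)\,(\phi(x)-\mathbb E\phi(x)).$$

Let $h$ solve $-\operatorname{div}(\bar a(u)\nabla h)=g$ in $\mathcal O$, vanishing at infinity in (a) and outside $\mathcal O$ in (b). Then
$$\mathbb E\Big(X_L-L^{-d/2}\sum_z h(z/L)\,\xi_z\Big)^2\to0 .\tag{1}$$
In particular, $X_L$ converges in annealed law to $N(0,\sigma^2\int h^2)$.

By linearity the convergence is joint in finitely many test functions. The limit is therefore the membrane field $\Phi$ solving $-\operatorname{div}(\bar a(u)\nabla\Phi)=\sigma\times$ white noise. For even $V$, symmetric $\xi$ and $u=0$, symmetry gives $\mathbb E\phi=0$ and makes $\bar a(0)$ a multiple of the identity.

**Method and credit.** We couple Langevin dynamics as in [FS], and view them as a nonlinear homogenization problem, following Armstrong and Dario [AD]. The link between scaling limits and homogenization goes back to [NS, GOS].

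The obstacle in [D] for $d=3$ is that heights of order $L^{1/2}$ are too large for the small De Giorgi–Nash exponent. We show instead that the difference of two nearly flat solutions homogenizes, which gives almost Lipschitz regularity. The iteration adapts ideas of Avellaneda–Lin [AL] and Armstrong–Smart [AS]. Related estimates appear in [AD], without disorder, and in [AFK], for differences of solutions of elliptic equations. Section 6 uses a Meyers-type perturbation argument in the spirit of [CN].

## 2. Preliminaries

Let $(B_x)$ be independent two-sided Brownian motions, independent of $\omega$. From now on $\mathbb P,\mathbb E$ refer to $(\omega,B)$, and $\mathbb P_B,\mathbb E_B$ to $B$ alone. Space shifts, and time shifts of the increments of $B$, preserve $\mathbb P$. Space shifts alone are ergodic, since the product of an ergodic system and a Bernoulli system is ergodic.

A *stationary field* $F(t,x)$ is obtained by shifting a random variable. By the multiparameter ergodic theorem [K, Ch. 6], if $F\in L^1$, its averages over the parabolic dilates of any rectangle converge almost surely to $\mathbb EF$.

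### Dynamics

A *solution* in a space-time region is a continuous function satisfying there, pathwise,
$$d\phi=(-\nabla^*V'(\nabla\phi)+\xi)\,dt+\sqrt2\,dB .$$
The difference $w=\phi-\tilde\phi$ of two solutions satisfies
$$\partial_tw+\nabla^*(a\nabla w)=0,\tag{2}$$
where $a=\int_0^1V''(s\nabla\phi+(1-s)\nabla\tilde\phi)\,ds\in[\lambda,1]$ is their *secant coefficient*.

In $\Lambda_L$ with boundary values $\psi$, the dynamics contracts exponentially. Starting it at time $-\infty$ gives a solution $\phi_L$ that is a time-covariant function of $B$. Under $\mathbb P_B$, each $\nabla\phi_L(t)$ has law $\mu_L^{\nabla\psi}[\omega]$. The Brascamp–Lieb variance inequality [BL], applied to exponential tilts, gives
$$\mathbb E_B\exp\Big(\sum_x v(x)\cdot(\nabla\phi_L-\mathbb E_B\nabla\phi_L)(0,x)\Big)\le\exp\big(\|v\|_{\ell^2}^2/2\lambda\big).\tag{3}$$

### Norms and linear estimates

Let $Q_r=(-r^2,0]\times\Lambda_r$, and let $\|\cdot\|_r$ be the normalized $L^2(Q_r)$ norm. Set
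$$D_r(w)=r^{-1}\inf_c\|w-c\|_r,\qquad \mathcal E_r(w)=\inf_pD_r(w-\ell_p).$$

A bar over a lattice function denotes its average over the two ends of an edge. Let $\chi\ge0$ be a cutoff vanishing at the initial time, and suppose (2) holds wherever $\chi w\neq0$. Testing with $\chi^2w$ gives the Caccioppoli inequality
$$\int\sum\bar\chi^2|\nabla w|^2\le C\int\sum\big(|\nabla\chi|^2+\chi|\partial_t\chi|\big)w^2,\tag{4}$$
where $|\nabla\chi|$ is maximized over the edges at each site.

We also use the parabolic Poincaré inequality for (2). On a cylinder of width $r$ and duration $Sr^2$, it states that $\inf_c\|w-c\|_{L^2}\le C_Sr\|\nabla w\|_{L^2}$. Its proof is that of Lemma 4 below, without averaging or noise.

### Rescaling

At scale $r$, put $w^\sharp(t,y)=r^{-1}w(r^2t,\lfloor ry\rfloor)$. Gradients and coefficients are rescaled without the prefactor.

Let $U=(-S,0)\times O$, with $O$ an open cube. "Locally in $U$" means on every $U'=(-S',0)\times O'$ with $S'<S$ and $O'\Subset O$. Given scales $r_n\to\infty$, a sequence $\phi_n$ is *$u$-flat in $U$* if
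$$\inf_c\|\phi_n^\sharp-u\cdot y-c\|_{L^2(U')}\to0\quad\text{for every such }U'.$$

## 3. Stationary solutions

Assume (H). For $m>0$ and a stationary $L^2$ vector field $F$, define
$$T_mF(t)=\int_0^\infty e^{-ms}\,\nabla e^{-s\nabla^*\nabla}\nabla^*F(t-s)\,ds .$$
With $b_j(k)=e^{ik_j}-1$, the space-time spectral multiplier of $T_m$ is
$$M_{m,\tau}(k)=\frac{b(k)b(k)^*}{m+i\tau+|b(k)|^2}.\tag{5}$$
It has norm at most $1$ and converges pointwise as $m\downarrow0$. Hence $T_m$ converges strongly to a contraction $T$ of $L^2(\mathbb P;\mathbb R^d)$. The operator $T$ kills constants. Each $TF$ is a mean-zero gradient field, and $\partial_tTF=\nabla\nabla^*(F-TF)$.

The Gaussian field
$$\zeta(t)=\sqrt2\int_{-\infty}^t\nabla e^{-(t-s)\nabla^*\nabla}dB(s)$$
satisfies $\mathbb E|\zeta(0,0)|^2=1$ and $d\zeta=-\nabla\nabla^*\zeta\,dt+\sqrt2\,\nabla dB$.

The map $s\mapsto s-V'(s)$ is $(1-\lambda)$-Lipschitz. So for each $p\in\mathbb R^d$ there is a unique stationary $L^2$ solution of
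$$\eta_p=p+\zeta+T(\eta_p-J_p),\qquad J_p=V'(\eta_p)-f .\tag{6}$$
It satisfies $\mathbb E\eta_p=p$ and $\|\eta_p-\eta_{p'}\|_{L^2}\le|p-p'|/\lambda$. Differentiating (6) gives $d\eta_p=-\nabla\nabla^*J_p\,dt+\sqrt2\,\nabla dB$. Thus $\eta_p=\nabla\phi_p$ for a solution $\phi_p$ on $\mathbb R\times\mathbb Z^d$.

### Linear correctors

Put $a_p=V''(\eta_p)$ and $c_p=1-a_p$. For $q\in\mathbb R^d$, let $F_{p,q}$ be the unique $L^2$ solution of
$$F_{p,q}=q+T^*(c_pF_{p,q}).$$
The adjoint $T^*$ is the time reversal of $T$. Hence $F_{p,q}=\nabla\Psi_{p,q}$, where $\partial_t\Psi_{p,q}=\nabla^*(a_p\nabla\Psi_{p,q})$. Define
$$\bar a(p)^{\mathsf T}q=\mathbb E[a_pF_{p,q}].$$
Since $a_p$ is bounded and continuous in probability in $p$, both $F_{p,q}\in L^2$ and $\bar a(p)$ are continuous in $p$.

For $F=F_{p,q}$ we have
$$|q|^2\le\|F\|_{L^2}^2\le|q|^2+(1-\lambda)^2\|F\|_{L^2}^2-|\mathbb E c_pF|^2 .$$
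Therefore $|q-\bar a(p)^{\mathsf T}q|=|\mathbb Ec_pF|\le(1-\lambda)|q|$, which proves ellipticity.

Taking difference quotients in (6) shows that $\eta_p$ has derivative $(1-Tc_p)^{-1}q$ in direction $q$. The operators $c_p(1-Tc_p)^{-1}$ and $c_p(1-T^*c_p)^{-1}$ are adjoint. It follows that $\bar a(p)$ is the Jacobian of $p\mapsto\mathbb EV'(\eta_p)$.

### Sublinearity

Let $A_s$ denote spatial averaging over translates of $\Lambda_s$.

**Lemma 4.** Let $F,J$ be stationary $L^2$ fields, and put $p=\mathbb EF$. Suppose $\nabla v=F$ and $dv=-\nabla^*J\,dt+\beta\,dB$, with $\beta\in\{0,\sqrt2\}$. For integers $1\le s\le r$,
$$D_r(v-\ell_p)\le C\Big(\frac sr\|F-p\|_{2r}+\|A_sF-p\|_{2r}+\|A_sJ-\mathbb EJ\|_{2r}+N_{r,s}\Big),\tag{7}$$
where $\mathbb P(N_{r,s}>t)\le Ce^{-cr^dt^2}$. In particular, $D_r(v-\ell_p)\to0$ almost surely.

*Proof.* Put $\tilde v=v-\ell_p$. Then $\|\tilde v-A_s\tilde v\|_r\le Cs\|F-p\|_{2r}$.

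Choose a probability weight $\kappa$ on $\Lambda_r$ with $\kappa\le Cr^{-d}$ and $|\nabla\kappa|\le Cr^{-d-1}$, and set $c(t)=\sum\kappa A_s\tilde v(t)$. The spatial Poincaré inequality gives
$$\|A_s\tilde v-c(\cdot)\|_r\le Cr\|A_sF-p\|_{2r}.$$
Moreover,
$$dc=-\sum\nabla\kappa\cdot(A_sJ-\mathbb EJ)\,dt+\beta\sum\kappa A_s\,dB .$$
Over time $r^2$ the drift contributes at most $Cr\|A_sJ-\mathbb EJ\|_{2r}$. The last term is a Brownian motion with variance rate at most $Cr^{-d}$. This proves (7).

For the last assertion, fix $s$ and let $r\to\infty$, using the ergodic theorem and Borel–Cantelli. Then let $s\to\infty$, using spatial ergodicity. ∎

Fix a countable dense set $\mathsf P\subset\mathbb R^d$, which may include any prescribed slope. By Lemma 4, almost surely $\phi_p$ is $p$-flat and $\Psi_{p,q}$ is $q$-flat, for all $p\in\mathsf P$ and all basis vectors $q$.

## 4. Finite volume and proof of Theorem 1

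**Lemma 5.** Assume (H). For almost every $\omega$, the following holds for all $u$ and all $\rho=\nabla\psi\in\mathcal X_u$. For every $U'=(-S,0)\times O'$ with $O'\Subset(-1,1)^d$, at scale $L$,
$$\inf_c\|\phi_L^\sharp-u\cdot y-c\|_{L^2(U')}\to0\quad\text{in }\mathbb P_B\text{-probability}.$$

*Proof.* Let $v=\phi_L-\psi$, which vanishes off $\Lambda_L$. Integration by parts in the Gibbs measure gives
$$\mathbb E_B\sum(V'(\rho+\nabla v)-f)\cdot\nabla v=|\Lambda_L|.$$
By convexity, and the one-dimensional Hardy inequality along coordinate lines,
$$\mathbb E_B\sum_{\Lambda_L}\frac{v(t,x)^2}{(L+1-|x|_\infty)^2}\le C\,\mathbb E_B\sum|\nabla v|^2\le C\sum_{\Lambda_{L+1}}(1+|\rho|^2+|f|^2)\le KL^d,\tag{8}$$
with $K=K(\omega,\rho)<\infty$.

Fix $\varepsilon>0$, $N\in\mathbb N$, $p\in\mathsf P$, and a cube $O''$ with $O'\Subset O''\Subset(-1,1)^d$. Since $\int_0^1ds/s=\infty$, there is $\chi\in C_c^\infty((-1,1)^d;[0,1])$ that equals $1$ near $\overline{O''}$ and satisfies
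$$|\nabla\chi(y)|\le\varepsilon/(1-|y|_\infty).$$
Write $w=\phi_L-\phi_p-c_L=v+v'$, where $v'=\psi-\phi_p-c_L$. By Rellich's theorem, $\psi$ is $u$-flat. So we can choose $c_L$ such that, $\mathbb P_B$-almost surely,
$$\limsup_L\ N^{-1}L^{-d-4}\int_{-2NL^2}^0\sum_{\Lambda_L}(v')^2\le C|u-p|^2.$$

The variables
$$Y_j=L^{-d-2}\int_{-jL^2}^{-(j-1)L^2}\sum_{x\in LO''}|\nabla\phi_L-\eta_p|^2$$
are identically distributed under $\mathbb P_B$. Apply (4) to $w$, with cutoff $\chi(x/L)$ times a function of $t$ that rises linearly from $0$ to $1$ on $[-2NL^2,-NL^2]$ and then stays equal to $1$. This bounds $N^{-1}\sum_{j\le N}Y_j$ by a term in $v$ plus a term in $v'$.

By (8), the first term has expectation at most $CK(\varepsilon^2+N^{-1})$ for large $L$. The second has almost sure upper limit at most $C_\chi|u-p|^2$. By concavity of $y\mapsto y\wedge1$,
$$\limsup_L\mathbb E_B(Y_1\wedge1)\le CK(\varepsilon^2+N^{-1})+C_\chi|u-p|^2 .$$
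Consequently
$$\lim_{\mathsf P\ni p\to u}\ \limsup_L\ \mathbb E_B(Y_j\wedge1)=0\quad\text{for each }j.$$
The parabolic Poincaré inequality for $w$ and the $p$-flatness of $\phi_p$ finish the proof. ∎

**Proof of Theorem 1.** *Necessity of (H).* For a tempered covariant Gibbs measure, integration by parts in $\phi(x)$ gives $\xi=\nabla^*\mu[\omega](V'(\eta))$. This is (H).

*Construction.* Assume (H), take $u\in\mathsf P$, and let $\mu^u[\omega]$ be the $\mathbb P_B$-law of $\eta_u(0,\cdot)$. It is covariant and tempered, with expected tilt $u$. Its annealed law is a factor of an ergodic system, so it is ergodic and carried by $\mathcal X_u$.

By Lemma 5 and (4), $\|\nabla\phi_L-\eta_u\|_{L/2}\to0$ in $\mathbb P_B$-probability for every $\rho\in\mathcal X_u$. Let $F(\omega,\eta)$ be bounded, local and Lipschitz in $\eta$, uniformly in $\omega$. Let $F_x$ be its shift by $x$. Time stationarity gives
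$$\frac1{|\Lambda_{L/4}|}\sum_{x\in\Lambda_{L/4}}\big|\mu_L^\rho[\omega](F_x)-\mu^u[\omega](F_x)\big|\to0 .\tag{9}$$

*Gibbs property.* Take $F=F^0(\eta)-\mu_n^\eta[\omega](F^0)$, with $F^0$ bounded, local and Lipschitz. This $F$ is admissible, by coupling the dynamics in $\Lambda_n$ and applying the maximum principle to (2). For large $L$, consistency gives $\mu_L^\rho(F_x)=0$ in (9). Taking $\rho\equiv u$ and then expectations, we obtain $\mathbb E|\mu^u[\omega](F)|=0$. Countably many $F^0$ suffice to give the DLR equations.

*Uniqueness and extremality.* Let $\mu[\omega]$ be a covariant Gibbs measure carried by $\mathcal X_u$. Let $\mathcal T$ be the intersection over $L$ of the $\sigma$-fields generated by height differences outside $\Lambda_L$. By Jensen's inequality,
$$\int|\mu(F_x\mid\mathcal T)-\mu^u(F_x)|\,d\mu\le\int|\mu_L^\rho(F_x)-\mu^u(F_x)|\,\mu(d\rho).$$
The expectation of the left side does not depend on $x$. By (9) and bounded convergence it is zero. So almost surely $\mu=\mu^u$ and $\mathcal T$ is trivial. Tail triviality is equivalent to extremality. ∎

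## 5. Linearization around flat solutions

**Lemma 6.** Assume (H). Almost surely, the following holds for all $u$, all $U$ and all scales $r_n\to\infty$.

Let $\phi_n,\tilde\phi_n$ be solutions in the dilates of $U$, both $u$-flat, with secant coefficient $a_n$. Let $w_n$ solve (2) there with coefficient $a_n$, and suppose $w_n^\sharp$ is bounded in $L^2$ locally in $U$. Then along a subsequence, locally in $U$,
$$w_n^\sharp\to W\ \text{ in }L^2,\qquad a_n\nabla w_n\rightharpoonup\bar a(u)\nabla W\ \text{ weakly in }L^2 .$$
In particular, $\partial_tW=\operatorname{div}(\bar a(u)\nabla W)$.

*Proof.* By (4), the gradients are locally bounded in $L^2$. By the equation, the rescaled time derivatives are locally bounded in $L^2H^{-1}$. The Aubin–Lions lemma, applied to lattice interpolations, gives a subsequence with
$$w_n^\sharp\to W,\qquad\nabla w_n\rightharpoonup\nabla W,\qquad a_n\nabla w_n\rightharpoonup j,\qquad\partial_tW=\operatorname{div}j .$$
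It remains to identify $j$. Fix a basis vector $q$, and write $F_p=F_{p,q}$ and $\Psi_p=\Psi_{p,q}$.

*Step 1: freezing the coefficient.* We claim that, in rescaled variables,
$$\epsilon(p):=\limsup_n\|(a_n-a_p)F_p\|_{L^2(U')}\to0\quad\text{as }\mathsf P\ni p\to u.\tag{10}$$
By flatness and (4), the $L^2(U')$ norms of $\nabla\phi_n-\eta_p$ and $\nabla\tilde\phi_n-\eta_p$ have upper limits at most $C|u-p|$. Define the stationary field
$$m_{p,s}=\max_i\sup_{|t|\le s}|V''_{x,i}(\eta_{p,i}+t)-V''_{x,i}(\eta_{p,i})| .$$
Then $|a_n-a_p|\le m_{p,s}+\mathbf 1\{|\nabla\phi_n-\eta_p|+|\nabla\tilde\phi_n-\eta_p|>s\}$. For rational $s,M>0$, the ergodic theorem and Chebyshev's inequality give
$$\epsilon(p)^2\le C\Big(\mathbb E\big[|F_p|^2\mathbf 1_{|F_p|>M}\big]+M^2\,\mathbb Em_{p,s}^2+M^2s^{-2}|u-p|^2\Big).$$
Only countably many stationary fields are used, so the null set does not depend on $u$.

As $p\to u$, we have $F_p\to F_u$ in $L^2$ and $\limsup\mathbb Em_{p,s}^2\le4\,\mathbb Em_{u,2s}^2$. The last quantity tends to $0$ with $s$, by continuity of $V''$. Letting $p\to u$, then $s\to0$, then $M\to\infty$ proves (10).

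*Step 2: Tartar's oscillating test functions.* Let $\vartheta\in C_c^\infty(U')$. Subtract constants so that $\Psi_p^\sharp\to q\cdot y$. The forward equation for $w_n$ and the backward equation for $\Psi_p$ give, with rescaled discrete gradients,
$$0=\int\partial_t\vartheta\,w_n^\sharp\Psi_p^\sharp-\nabla(\vartheta\Psi_p^\sharp)\cdot a_n\nabla w_n+\nabla(\vartheta w_n^\sharp)\cdot a_pF_p .$$
Expand using $\nabla(vv')=\bar v\,\nabla v'+\bar v'\,\nabla v$. The terms containing both $F_p$ and $\nabla w_n$ combine to $\bar\vartheta\,\nabla w_n\cdot(a_p-a_n)F_p$, whose integral is $O(\epsilon(p))$ in the limit. Every other term is a product of a strongly and a weakly convergent factor, and $a_pF_p\rightharpoonup\bar a(p)^{\mathsf T}q$.

Let $n\to\infty$ and then $p\to u$. We obtain
$$0=\int\partial_t\vartheta\,W\,(q\cdot y)-(q\cdot y)\nabla\vartheta\cdot j+W\nabla\vartheta\cdot\bar a(u)^{\mathsf T}q .$$
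Subtract the equation $\partial_tW=\operatorname{div}j$ tested with $\vartheta\,(q\cdot y)$. This leaves $\int\vartheta\,q\cdot(j-\bar a(u)\nabla W)=0$. ∎

## 6. A polynomial rate for independent disorder

**Lemma 7.** Assume (I). There is $\alpha=\alpha(d,\lambda)\in(0,\frac12]$ such that
$$\mathbb E\,D_r(\phi_p-\ell_p)^2\le C(1+|p|)^2r^{-\alpha/2}\qquad(r\ge1).$$

*Proof.* For a stationary field $F$, let $F^\circ$ be the field obtained by resampling the potentials, the random field and the Brownian motion at site $0$. Define
$$[F]_\alpha^2=\sum_x\langle x\rangle^\alpha\,\mathbb E|F(0,x)-F^\circ(0,x)|^2 .$$

*Step 1: a weighted bound for $T$.* Uniformly in $m$ and $\tau$, the multiplier $M=M_{m,\tau}$ in (5) satisfies $|M|\le1$ and $|\nabla_kM|\le C/|k|$ on the torus. Hence
$$\int\frac{|M(k)-M(k')|^2}{|k-k'|^{d+1/2}}\,dk'\le C|k|^{-1/2}.$$
The fractional Hardy inequality $\int|k|^{-1/2}|v|^2\le C\|v\|_{H^{1/4}}^2$ holds for all $d\ge1$. Using the Gagliardo form of the norm, we conclude that multiplication by $M$ is bounded on $H^{1/4}(\mathbb T^d)$.

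Equivalently, the associated convolution has norm at most some $C_0(d)\ge1$ on $\ell^2$ with weight $\langle x\rangle^{1/2}$. Its unweighted norm is at most $1$. By interpolation, its norm with weight $\langle x\rangle^\alpha$ is at most $C_0^{2\alpha}$.

The operator $T_m$ is convolution with an integrable kernel, so it commutes with resampling. Also, $F-F^\circ$ is stationary in time. The spectral theorem in time gives $[T_mF]_\alpha\le C_0^{2\alpha}[F]_\alpha$, and Fatou's lemma gives the same bound for $T$. Fix $\alpha\in(0,\frac12]$ with $(1-\lambda)C_0^{2\alpha}<1$.

*Step 2: influences of $\eta_p$ and $J_p$.* The standard gradient bounds for the lattice heat kernel and Green function give
$$[\zeta]_\alpha^2\le C\int_0^\infty(1+s)^{\alpha/2-1-d/2}ds<\infty,\qquad[f]_\alpha^2\le C\sum_x\langle x\rangle^{\alpha+2-2d}<\infty .$$
The second bound is needed only for $d\ge3$, since otherwise $f=0$. Furthermore,
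$$[\eta-V'(\eta)]_\alpha\le(1-\lambda)[\eta]_\alpha+\|\eta\|_{L^2},$$
where the last term accounts for the change of the potentials at $0$.

The Picard iterates for (6), started at $0$, have $L^2$ norms at most $C(1+|p|)$. By Step 1, their seminorms $[\cdot]_\alpha$ obey a bound of the same form. Fatou's lemma then gives
$$[\eta_p]_\alpha+[J_p]_\alpha\le C(1+|p|).$$

*Step 3: spatial averages.* The Efron–Stein inequality and stationarity give
$$\operatorname{Var}(A_sF(0,0))\le\mathbb E\|A_s(F-F^\circ)(0,\cdot)\|_{\ell^2}^2\le Cs^{-\alpha}[F]_\alpha^2 .$$
For the last inequality, split $F-F^\circ$ at $|x|=s$. On the outer part use $\|A_s\|_{\ell^2\to\ell^2}\le1$. On the inner part use $\|A_s\|_{\ell^1\to\ell^2}\le Cs^{-d/2}$ and Cauchy–Schwarz.

Now take $s=\lfloor\sqrt r\rfloor$ in (7). ∎

## 7. Proof of Theorem 2

Put $\gamma=\alpha/(2d+6)$.

**Proposition 8.** Assume (I). Almost surely, for every $u$ there are $\delta_0>0$ and $R_0,C<\infty$ with the following properties.

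(i) If $\phi$ is a solution in $Q_R$ and $D_R(\phi-\ell_u)\le\delta_0$, then
$$D_r(\phi-\ell_u)\le C\big(D_R(\phi-\ell_u)+r^{-\gamma}\big)\qquad(R_0\le r\le R).$$

(ii) Let $\phi_n,\tilde\phi_n$ be solutions in $Q_{R_n},Q_{\tilde R_n}$, where $R_n,\tilde R_n\to\infty$. Suppose $D_{R_n}(\phi_n-\ell_u)\to0$ and $D_{\tilde R_n}(\tilde\phi_n-\ell_u)\to0$. Then $D_r(\phi_n-\tilde\phi_n)\to0$ for every fixed $r$.

*Proof.* *Step 1: one scale.* There is $C_1=C_1(d,\lambda)\ge1$ with the following property on the event of Lemma 6. Given $u$ and $\theta\in(0,\frac14)$, there is $\delta>0$ such that, for all large $r$, any two solutions in $Q_r$ with $D_r(\phi-\ell_u)\le\delta$ and $D_r(\tilde\phi-\ell_u)\le\delta$ satisfy
$$D_{\theta r}(\phi-\tilde\phi)\le C_1D_r(\phi-\tilde\phi),\qquad\mathcal E_{\theta r}(\phi-\tilde\phi)\le C_1\theta\,D_r(\phi-\tilde\phi).\tag{11}$$

Suppose not, and take counterexamples with $\delta\to0$ and $r\to\infty$. Normalize their differences to have mean zero and $D_r=1$. Lemma 6 gives a limit $W$ of normalized $L^2$ norm at most $1$ on $(-1,0)\times(-1,1)^d$, solving $\partial_tW=\operatorname{div}(\bar a(u)\nabla W)$.

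Interior estimates bound $\nabla W$, $\nabla^2W$ and $\partial_tW$ by $C(d,\lambda)$ on the half-size cylinder. So the continuum quantities satisfy $D_\theta(W)\le C$ and $\mathcal E_\theta(W)\le C\theta$. With $C_1=2C$, this contradicts strong convergence.

Fix a deterministic $\theta<\frac14$ with $C_1\theta^\gamma\le\frac12$, and set $r_k=\theta^{-k}$.

*Step 2: a net of flat solutions.* Fix $M\in\mathbb N$. Almost surely, for all large $k$,
$$D_{r_k}(\phi_p-\ell_p)\le r_k^{-\gamma}\quad\text{for all }p\in r_k^{-\gamma}\mathbb Z^d\text{ with }|p|\le M.\tag{12}$$
Indeed, by Lemma 7 and a union bound, the failure probability is at most $Cr_k^{\gamma(d+2)-\alpha/2}=Cr_k^{-\gamma}$, which is summable. We work on the event where this holds for every $M$.

*Step 3: proof of (i).* Let $N$ be maximal with $r_N\le R$. Set
$$d_k=D_{r_k}(\phi-\ell_u),\qquad e_k=\mathcal E_{r_k}(\phi),$$
and let $p_k$ attain the infimum defining $e_k$. Comparing affine functions gives
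$$d_k\asymp e_k+|p_k-u|,\qquad|p_{k-1}-p_k|\le Ce_k,\qquad d_N\le CD_R(\phi-\ell_u).$$

Suppose $d_k\le\delta/3$ and $k\ge k_0$, with $k_0$ large. Choose $p$ in the net (12) with $|p-p_k|\le Cr_k^{-\gamma}$. Then
$$D_{r_k}(\phi-\phi_p)\le e_k+Cr_k^{-\gamma},\qquad D_{r_k}(\phi_p-\ell_u)\le2d_k+Cr_k^{-\gamma}\le\delta .$$
By (11) and (12),
$$e_{k-1}\le\mathcal E_{r_{k-1}}(\phi-\phi_p)+\mathcal E_{r_{k-1}}(\phi_p)\le\tfrac12e_k+Cr_k^{-\gamma}.$$
So if $d_j\le\delta/3$ for all $k<j\le N$, summation gives $\sum_{j=k}^Ne_j\le2e_N+Cr_k^{-\gamma}$. It follows that
$$d_k\le C(d_N+r_k^{-\gamma}),\tag{13}$$
with $C$ independent of $k$, $k_0$ and $N$.

Choose $k_0$ large and $\delta_0$ small, so that the right side of (13) is at most $\delta/3$ for $k\ge k_0$. Downward induction then gives (13), and $d_k\le\delta/3$, for all $k_0\le k\le N$. This proves (i).

*Step 4: proof of (ii).* Fix $k_0\le k\le m$. For large $n$, Step 3 shows that both solutions satisfy the hypothesis of (11) at every scale $r_k,\dots,r_m$. The first inequality of (11), followed by (13), gives
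$$\limsup_nD_{r_k}(\phi_n-\tilde\phi_n)\le C_1^{m-k}\limsup_nD_{r_m}(\phi_n-\tilde\phi_n)\le C(C_1\theta^\gamma)^m\le C2^{-m}.$$
Let $m\to\infty$. ∎

**Proof of Theorem 2.** Fix $\omega$ with the following properties, each of which holds almost surely:

* Lemma 5 holds.
* Proposition 8 and the flatness of $\phi_p$, $p\in\mathsf P$, hold $\mathbb P_B$-almost surely.
* For $p\in\mathsf P$, the measure $\mu^p[\omega]$ is Gibbs and is carried by $\mathcal X_p$.
* For $p\in\mathsf P$, the mean $m_p=\mathbb E_B\eta_p(0,\cdot)$ lies in $\mathcal X_p$.

Now let $u$ be arbitrary.

*Convergence.* Take $\rho,\tilde\rho\in\mathcal X_u$ and $L_n,\tilde L_n\to\infty$, with stationary dynamics $\phi_{L_n},\tilde\phi_{\tilde L_n}$. By Lemma 5, every subsequence has a further subsequence along which the hypotheses of Proposition 8(ii) hold almost surely, with radii $L_n/2$ and $\tilde L_n/2$. Hence, for each $x$,
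$$\int_{-1}^0|\nabla\phi_{L_n}-\nabla\tilde\phi_{\tilde L_n}|^2(t,x)\,dt\to0\quad\text{in }\mathbb P_B\text{-probability}.$$
By joint time stationarity, $\nabla\phi_L(0,x)$ is Cauchy in probability, and its limit $\eta(x)$ does not depend on $\rho$. Let $\mu$ be the law of $\eta$. Then $\mu_L^\rho\to\mu$ for all $\rho\in\mathcal X_u$. The measure $\mu$ is Gibbs because $\rho\mapsto\mu_n^\rho$ is weakly continuous.

*Uniqueness.* If $\nu$ is Gibbs and carried by $\mathcal X_u$, then $\nu=\int\mu_L^\rho\,\nu(d\rho)\to\mu$. So $\nu=\mu$.

*The limit has slope $u$.* The bound (3) passes to the limit $\eta$. By the uniqueness just proved, it also holds for $\eta_p(0,\cdot)$ when $p\in\mathsf P$. Put $m=\mathbb E_B\eta$.

By (3), the mean of $\eta-m$ over the $r$-dilate of a rectangle exceeds $\varepsilon$ in size with probability at most $Ce^{-c\varepsilon^2r^d}$. Integrating (3) over Gaussian $v$ of variance $\lambda/2$ gives
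$$\mathbb E_B\exp\Big(\frac\lambda4\sum_{\Lambda_r}|\eta-m|^2\Big)\le2^{d|\Lambda_r|/2}.$$
By Borel–Cantelli, $\eta-m\in\mathcal X_0$ almost surely. It remains to show $m\in\mathcal X_u$.

Let $|\cdot|_r$ be the normalized $\ell^2(\Lambda_r)$ norm. Take $p\in\mathsf P\setminus\{u\}$ close to $u$, and put $Z=\eta-\eta_p(0,\cdot)$. By Proposition 8(i), the flatness of $\phi_p$, and (4), we have almost surely, along a subsequence of $L$,
$$\limsup_r\limsup_L\|\nabla\phi_L-\eta_p\|_r\le C|u-p|,$$
with $C=C(d,\lambda)$. Time stationarity, concavity and Fatou's lemma give
$$\limsup_r\mathbb E_B(|Z|_r^2\wedge1)\le C|u-p|^2 .$$
Set $s=|u-p|^{1/2}$ and $A=\{|Z|_r\le s\}$. For large $r$ we have $\mathbb P_B(A^c)\le Cs^2$. Also $\mathbb E_B|Z-\mathbb E_BZ|_r^2\le C$, by (3). Therefore
$$\mathbb P_B(A)\,|\mathbb E_BZ|_r\le|\mathbb E_B[Z\mathbf 1_A]|_r+|\mathbb E_B[(Z-\mathbb E_BZ)\mathbf 1_{A^c}]|_r\le Cs .$$
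Thus $\limsup_r|m-m_p|_r\le C|u-p|^{1/2}$. Letting $p\to u$ gives $m\in\mathcal X_u$.

*Extremality.* If $\mu$ is a nontrivial mixture of two Gibbs measures, both are carried by $\mathcal X_u$. So both equal $\mu$. ∎

## 8. Proof of Theorem 3

Realize the interface at time $0$ by $\phi=\phi_u$ in case (a), and by $\phi=\phi_L$ in case (b). By (3), and the Poincaré inequality in case (b),
$$\mathbb E(X_L-\mathbb E_BX_L)^2\le CL^{-2}.$$
So it suffices to show that the centred variable
$$Z_L=\mathbb E_BX_L-L^{-d/2}\sum_zh(z/L)\xi_z$$
tends to $0$ in $L^2$.

We use the Nash–Aronson bound [GOS, Appendix B]. For time-dependent coefficients in $[\lambda,1]$, the fundamental solution of (2) satisfies
$$0\le P(t,x;s,z)\le\frac{C}{(1\vee(t-s))^{d/2}}\exp\Big(-\frac{c|x-z|}{1\vee\sqrt{t-s}}\Big),$$
with constants depending only on $d$ and $\lambda$. The kernel killed outside $\Lambda_L$ is smaller.

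### Step 1: resampling one site

Let $\xi'$ be an independent copy of $\xi_0$, and put $\Delta_z=\xi_z-\xi'$. Let $\phi^z$ be the dynamics with $\xi_z$ replaced by $\xi'$, and let $a$ be the secant coefficient of $\phi$ and $\phi^z$. Define
$$\mathcal G_z(t,x)=\int_{-\infty}^tP(t,x;s,z)\,ds,$$
using the killed kernel in case (b). Then
$$\partial_t\mathcal G_z+\nabla^*(a\nabla\mathcal G_z)=\mathbf 1_{\{z\}},\qquad0\le\mathcal G_z(t,x)\le C\langle x-z\rangle^{2-d},\tag{14}$$
where the equation holds in $\Lambda_L$ in case (b). By (4), for $R\ge1$ and every time interval $I$ of length at least $R^2$,
$$\frac1{|I|}\int_I\sum_{R\le|x-z|\le2R}|\nabla\mathcal G_z|^2\le CR^{2-d}.\tag{15}$$
Given $(\xi,\xi')$, the field $\mathcal G_z$ is stationary in time. Summing (15) over dyadic annuli gives
$$\mathbb E_B\sum_{|x-z|\ge R}|\nabla\mathcal G_z(0,x)|^2\le CR^{2-d}.\tag{16}$$

We claim that
$$\nabla\phi-\nabla\phi^z=\Delta_z\nabla\mathcal G_z .\tag{17}$$
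In case (b) this follows from Duhamel's formula and the exponential decay of the killed kernel.

In case (a), let $\Gamma$ be the difference of the two sides. It is a time-stationary gradient field with $\partial_t\Gamma=-\nabla\nabla^*(a\Gamma)$. The norm $\|\Gamma\|^2:=\sum_x\mathbb E|\Gamma(0,x)|^2$ is finite, by (16) and Step 2 of Lemma 7. Here we use that resampling $\xi_z$ alone has no larger mean-square effect than resampling all the variables at $z$.

In Fourier variables,
$$(i\tau+|b|^2)\hat\Gamma=bb^*\widehat{(1-a)\Gamma}.$$
Hence $\|\Gamma\|\le(1-\lambda)\|\Gamma\|$, and so $\Gamma=0$.

### Step 2: Efron–Stein

Put $g_L=L\nabla^*[\mathbf g(\cdot/L)]$ in case (a), and $g_L=g(\cdot/L)$ in case (b). In both cases $g_L(x)=g(x/L)+O(1/L)$, with support in $\Lambda_{CL}$. Define
$$H_L(z)=L^{-2}\,\mathbb E_B\sum_xg_L(x)\,\mathcal G_z(0,x).$$
By (14), $|H_L|\le C$. The Efron–Stein inequality and (17) give
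$$\mathbb EZ_L^2\le L^{-d}\sum_z\mathbb E\big[\Delta_z^2\,(H_L(z)-h(z/L))^2\big],\tag{18}$$
where the sum is over $\Lambda_L$ in case (b).

### Step 3: homogenization of $\mathcal G_z$

Fix $y_0\in\mathcal O$, let $z=\lfloor Ly_0\rfloor$, and put
$$W_L(t,y)=L^{d-2}\mathcal G_z(L^2t,\lfloor Ly\rfloor).$$
Let $\bar G$ be the Green function of $-\operatorname{div}(\bar a(u)\nabla)$ in $\mathcal O$, with Dirichlet conditions in case (b). We claim that $W_L\to\bar G(\cdot,y_0)$ in probability, in $L^1((-1,0)\times K)$ for each compact $K\subset\mathcal O$.

Take any subsequence. By Lemmas 4 and 5, there is a further subsequence along which, almost surely, $\Delta_z/L\to0$ and $\phi$ is $u$-flat in every cylinder over $\mathcal O$. By (14) and (17), $\phi-\Delta_z\mathcal G_z$ is then also $u$-flat. Away from $z$ it is a solution for the original disorder, and its secant coefficient with $\phi$ is $a$. So Lemma 6 applies to $L^{d-1}\mathcal G_z$ over cubes compactly contained in $\mathcal O\setminus\{y_0\}$.

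Near the pole, (14), (15) and Cauchy–Schwarz on dyadic annuli give, for unit time intervals $I$ and $\varepsilon<1$,
$$\int_I\int_{|y-y_0|<\varepsilon}(|W_L|+|\nabla W_L|)\le C(\varepsilon+L^{-1}).$$
Thus $(W_L)$ is precompact in $L^1_{\rm loc}$, and we may pass to the limit in (14) across the pole. Every limit point $W$ satisfies, on $(-\infty,0)\times\mathcal O$,
$$\partial_tW-\operatorname{div}(\bar a(u)\nabla W)=\delta_{y_0},\qquad0\le W\le C|y-y_0|^{2-d}.$$
In case (b), $W$ has zero lateral trace, because (15) holds across the boundary.

The difference $W-\bar G(\cdot,y_0)$ solves the homogeneous equation for all negative times. It is bounded: near $y_0$ this follows from its uniform local $L^1$ bound and interior regularity. In case (a) it decays at spatial infinity, uniformly in time. In case (b) it vanishes on the lateral boundary. In either case it is zero, which proves the claim.

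### Step 4: conclusion

By time stationarity,
$$H_L(z)=\mathbb E_B\int_{-1}^0\int g_L(\lfloor Ly\rfloor)\,W_L(t,y)\,dy\,dt .$$
The double integral is uniformly bounded. By Step 3, $H_L(\lfloor Ly_0\rfloor)\to\int g\,\bar G(\cdot,y_0)=h(y_0)$ in probability.

The variables $\Delta_z^2$ have a fixed integrable law. So the expectation in (18) at $z=\lfloor Ly_0\rfloor$ is uniformly bounded and tends to $0$. By dominated convergence in $y_0$, the sites with $|z|\le ML$ contribute $o(1)$ to (18), for every fixed $M$. This settles case (b).

In case (a) we must also bound the far sites. Summation by parts and Cauchy–Schwarz give
$$H_L(z)^2\le CL^{d-2}\sum_{x\in\Lambda_{CL}}\mathbb E_B|\nabla\mathcal G_z(0,x)|^2 .$$
By spatial stationarity and (16), for large $M$,
$$L^{-d}\sum_{|z|>ML}\mathbb E[\Delta_z^2H_L(z)^2]\le CL^{d-2}\,\mathbb E\Big[\Delta_0^2\sum_{|x|\ge ML/2}|\nabla\mathcal G_0(0,x)|^2\Big]\le CM^{2-d}.$$
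Since $g$ is a divergence, $|h(y)|\le C\langle y\rangle^{1-d}$. So the terms involving $h$ obey the same bound. Letting $L\to\infty$ and then $M\to\infty$ proves (1).

Finally, $h$ is bounded and $L^{-d}\sum_zh(z/L)^2\to\int h^2$. Lindeberg's theorem gives the Gaussian limit. ∎

**Scope.** All three theorems use the uniform bounds $\lambda\le V''\le1$. Theorem 2 uses independence only through Lemma 7, and no rate of convergence is claimed. I do not know whether Theorem 2 holds under (H) alone.
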